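\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\def\kk{\Bbbk}\def\ZZ{\mathbb Z}\def\ot{\otimes}
\def\C{\mathcal C}\def\F{\mathcal F}\def\T{\mathcal T}\def\G{\mathcal G}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\e{\varepsilon}
\def\l{\lambda}\def\w{\omega}
\def\Ad{\mathrm{Ad}}\def\Ext{\mathrm{Ext}}\def\pol{\mathrm{pol}}

\begin{document}

\begin{center}
{\bf\LARGE Classification of the GL(n) Quantum Matrix Groups at Roots of Unity}\\[3ex]
Claude. Autonomous unpublished manuscript
\end{center}

{\bf Abstract.}
We study the quantum matrix groups given by a Hecke R-matrix whose odd quantum plane has the classical Poincar\'e series. We classify them in every dimension $n$ and every characteristic when the parameter $q$ is a root of unity of order at least four. They correspond bijectively to Belavin--Drinfeld triples with a compatible bicharacter. No ansatz and no classical limit are assumed. At order three there are further solutions. We show that those without invariant subspaces, such as the elliptic solution of Ewen and Ogievetsky, occur in no dimension $n>1$ other than three.

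\section*{Introduction}

Many nonstandard deformations of GL($n$) are known. Belavin and Drinfeld \cite{BD} described the quasitriangular classical r-matrices by triples, that is, by nilpotent partial isometries of the Dynkin diagram. Gerstenhaber, Giaquinto and Schack \cite{GGS} proposed an R-matrix for each triple, and Schedler \cite{Sch}, building on \cite{ESS}, proved that it solves the Yang--Baxter equation. Whether this list is complete is a different question, since deformation theory \cite{FG} sees only the solutions near the standard ones. Ewen and Ogievetsky \cite{EO} prescribed the Poincar\'e series instead of a classical limit and solved the resulting equations for $n=3$. The later classification results known to us stay in dimension three \cite{Ohn,Skr,SS} or assume a compact real form \cite{NY}. Roots of unity are especially difficult. The Hecke algebras are then not semisimple, and it is there that the exceptional solutions of \cite{EO} appear.

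Let $\kk$ be an algebraically closed field, $v\in\kk^\times$ and $q=v^2\ne\pm1$. A {\em Hecke symmetry} on a vector space $V$ is an operator $R$ on $V\ot V$ with
\[
R_{12}R_{23}R_{12}=R_{23}R_{12}R_{23},\qquad (R-v)(R+v^{-1})=0 .
\]
It is considered up to conjugation by $g\ot g$, $g\in{\rm GL}(V)$. Its even and odd planes are $S=T(V)/({\rm im}(R-v))$ and $\Lambda=T(V)/(\ker(R-v))$, and its quantum matrices are defined by $RT_1T_2=T_1T_2R$. We call $R$ {\em of type} GL($n$) if $\Lambda$ has the Poincar\'e series $(1+t)^n$. This will imply that the even plane and the matrix algebra have the classical series too.

Our main result is that {\em for $q^2\ne1$ and $q^3\neq1$ the Hecke symmetries of type ${\rm GL}(n)$ are exactly the R-matrices attached to Belavin--Drinfeld triples}. The order of $q$ need not be large compared with $n$, and the characteristic is arbitrary. For $q$ of order three the statement is false. We do not list all solutions there, but we prove that each has a proper invariant subspace unless $n$ is 1 or 3. The values $q=\pm1$ are not treated.

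The main work is done over finite fields, where $q$ is always a root of unity. Section 1 turns $R$ into a fiber functor. Section 2 uses the finiteness of the field to show that the Galois object of this functor has no zero divisors. Section 3 deduces that $R$ has an invariant subspace. Section 4 uses this repeatedly to degenerate $R$ to a standard R-matrix, and then recovers $R$ from its degeneration. The two theorems and a summary table stand at the beginning of that section. Section 5 treats Poincar\'e series and orderings, and the appendix gives the R-matrices.

\section{Quantum planes and their fiber functors}

Until the end of section 3, $\kk$ is the algebraic closure of $\mathbb F_p$ and $\ell\ge3$ is the order of $q$. For odd $\ell$ we assume $v^\ell=1$, as we may replace $(R,v)$ by $(-R,-v)$. Then always $v^\ell=\pm1$ and $v^{\ell^2}=1$.

Our induction involves several planes at once. A {\em block form} of $R$ is a decomposition $V=V_1\oplus\dots\oplus V_s$ such that
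\[
R(V_j\ot V_k)=V_k\ot V_j\quad\hbox{for } j\ge k
\]
and $R$ is of type GL($n_j$) on $V_j$. Let $R^\circ$ act on $V_j\ot V_k$ as $R$ for $j\ge k$ and as $R^{-1}$ for $j<k$. Then $R-R^\circ$ is a scalar on each $V_j\ot V_k$. A subspace $W\subset V_j$ is {\em invariant} if, for one of the two signs,
\begin{equation}\label{inv}
(R^\circ)^{\pm1}(W\ot V)=V\ot W .
\end{equation}

{\bf i) The standard quantum group.}
Let $G=\prod_j{\rm GL}(n_j)$. Its weight lattice $\ZZ^n$ has the orthonormal basis $\e_a$, and its simple roots are $\a_i=\e_i-\e_{i+1}$ with $i,i+1$ in one block. Let $U$ be Lusztig's quantum group of $G$ over $\kk$, with divided powers and with
\[
\Delta E_i=E_i\ot1+K_i\ot E_i,\qquad \Delta F_i=F_i\ot K_i^{-1}+1\ot F_i .
\]
Its finite dimensional weight modules form the category $\C$ of comodules over the standard function algebra $O$. Let $N_j$ be the vector module of the $j$-th factor. There are two braidings, $c^+$ and $c^-_{X,Y}=(c^+_{Y,X})^{-1}$. For $x,y$ of weights $\l,\mu$,
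\begin{equation}\label{braid}
c^+(x\ot y)=v^{-(\l,\mu)}\Big(y\ot x-(v-v^{-1})\sum_iF_iy\ot E_ix+\cdots\Big),
\end{equation}
where the omitted terms apply longer products of the $F_i$ to $y$ and of the $E_i$ to $x$. On $N_j\ot N_j$ the operator $c^-$ is the standard Hecke symmetry.

We use the following standard facts \cite{Don,Lus}.

(A) The polynomial modules of a given multidegree form a finite highest weight category. Its tilting modules are the summands of sums of tensor products of exterior powers of the $N_j$. For every $X$ there is a polynomial tilting module $T\ne0$ with $T\ot X$ tilting. By Kempf's vanishing theorem a large Steinberg module will do.

(B) For $r\ge0$ the $\ell p^r$-th powers of the matrix generators of $O$ commute with all generators up to sign. They are the matrix generators of a Hopf subalgebra $O^{(r)}\cong\kk[G]$. We denote its vector comodules by $N_j^{(r)}$.

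(C) Call a simple module $L$ {\em restricted} if its highest weight satisfies $0\le(\l,\a_i)<\ell$ for all $i$. Such an $L$ is simple under the $E_i,F_i$ alone. Every simple module has the form $L\ot Z$ with $Z$ a simple $O^{(0)}$-comodule.

Let $\C_0$ consist of the modules killed by all $E_i$ and $F_i$. Their weights satisfy $(\l,\a_i)\in\ell\ZZ$. By (C), for $Z\in\C_0$ the submodules of $L\ot Z$ are the $L\ot Z'$ with $Z'\subset Z$. By (\ref{braid}), $c^+_{Z,Y}=c^-_{Z,Y}$ if $Z\in\C_0$ and the weights of $Z$ and $Y$ pair into $\ell\ZZ$.

{\bf ii) The fiber functor.}
We fix a block form of $R$.

\begin{lemma}\label{functor}
There is an exact monoidal functor $\F$ from $\C$ to vector spaces which preserves dimensions and takes $N_j$ to $V_j$ and $c^-_{N_j,N_k}$ to $R^\circ$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the $q$-Schur category, realized as the monoidal category of right modules over the Hecke algebras $\mathcal H_r$ induced from sign characters of Young subalgebras. A Hecke symmetry on a space $W$ gives a monoidal functor $Y\mapsto Y\ot_{\mathcal H_r}W^{\ot r}$ on $\mathcal S$, which takes the sign module of degree $r$ to $\Lambda^r$. Divide $\mathcal S$ by the tensor ideal generated by the sign modules of degree $>d$, and complete under sums and summands. By \cite[Theorem 4]{Bru}, the functor of the standard symmetry identifies the result with the category of polynomial tilting modules of quantum GL($d$).

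Hence $V_j$ defines a monoidal functor on the polynomial tilting modules of the $j$-th factor. Consider the braid relation on $V_j\ot V_k\ot V_l$ for $j\ge k\ge l$. It says that the exchange maps $R^\circ$ between different blocks commute with the Hecke actions and satisfy the braid relation among themselves. They therefore combine the $s$ functors into one monoidal functor on the polynomial tilting modules of $G$. It preserves dimensions, because it does so on products of exterior powers, whose classes span the split Grothendieck group.

By (A) the bounded homotopy category of these modules is the bounded derived category of polynomial modules. We obtain a monoidal triangulated functor $\F$ from the latter to graded vector spaces. For $X$ and $T$ as in (A), $\F(T)\ot\F(X)=\F(T\ot X)$ lies in degree zero, and $\F(T)\ne0$. So $\F(X)$ lies in degree zero, and $\F$ is exact and preserves dimensions. (This is the usual argument for abelian envelopes, cf.\ \cite{Cou}.) Finally, $\C$ arises by inverting the determinants. Since $\F$ sends them to lines, it extends to $\C$.
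\end{proof}

By \cite{Ulb}, $\F$ comes from a Galois object. This is a locally finite $U$-module algebra $B$ with
\begin{equation}\label{gal}
\F(X)=(X\ot B)^U,\qquad \F(X)\ot B\cong X\ot B
\end{equation}
by right multiplication. The tensor product of $\xi=\sum x\ot a$ and $\eta=\sum y\ot b$ is $\sum x\ot y\ot ba$. Up to reversing the product, $B$ is the algebra $\F(O)$. The subalgebras $O_\pol$ (generated by the matrix entries), $O^{(r)}$ and $O^{(r)}_\pol$ give subalgebras $B_\pol$, $B^{(r)}$ and $B^{(r)}_\pol$.

{\bf iii) Two families of modules.}
Let $H$ be the Hopf algebra of matrix coefficients of the spaces $\F(Y)$. Let the coefficient given by $\varphi\in\F(Y)^*$ and $\eta\in\F(Y)$ act on $\F(X)$ by
\[
\xi\mapsto(\varphi\ot1)\,\F(c^\pm_{X,Y})(\xi\ot\eta).
\]
This defines right $H$-modules $\Phi^\pm(X)$, and the functors $\Phi^\pm$ are exact and monoidal. {\em Submodules of $\Phi^\pm(N_j)$ are invariant subspaces of $V_j$.} Let $\T^\pm$ be the category of subquotients of the modules $\Phi^\pm(X)$.

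Let $m$ be the product of $B$. The braided centers
\[
A^\pm=\{a\in B:\ ab=m\,c^\pm(a\ot b)\ \hbox{ for all } b\in B\}
\]
are $U$-stable subalgebras. For $\xi,\eta$ as above, naturality of the braiding gives
\[
\eta\ot\xi=\sum y\ot x\ot ab,\qquad
\F(c^\pm)(\xi\ot\eta)=\sum y\ot x\ot m\,c^\pm(a\ot b).
\]
So the invariant vectors of $\Phi^\pm(X)$ are the elements of $(X\ot A^\pm)^U$. By duality,
\begin{equation}\label{hom}
{\rm Hom}_H(\Phi^\pm X,\Phi^\pm Y)={\rm Hom}_U(X,Y\ot A^\pm).
\end{equation}
If $f$ corresponds to $\iota$ here, then (\ref{gal}) identifies $f\ot1$ with the right $B$-linear extension of $\iota$.

\section{Finiteness and absence of zero divisors}

The algebra $H$ is finitely generated, and everything in section 1 is defined over a finite field. Over that field $H$ has only finitely many modules of each dimension. Since $\dim\Phi^+(N_j^{(r)})=n_j$ for all $r$, there are $r<r'$ with
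\begin{equation}\label{period}
\Phi^+(N_j^{(r')})\cong\Phi^+(N_j^{(r)})\qquad\hbox{for all } j .
\end{equation}
The same holds for $\Phi^-$, which agrees with $\Phi^+$ on these modules.

\begin{lemma}\label{finite}
$\T^\pm$ is the module category of a finite dimensional quotient Hopf algebra of $H$. Every submodule of $\Phi^\pm(Y)$ is the image of a map $\Phi^\pm(X)\to\Phi^\pm(Y)$.
\end{lemma}

\begin{proof}
An ordered monomial of large degree in $O_\pol$ contains an $\ell p^{r'}$-th power. By (B), a polynomial module of large degree is therefore a subquotient of a sum of modules $X\ot N_j^{(r')}$ of the same degree, with $X$ polynomial. After applying $\Phi^\pm$ we can lower the degree by (\ref{period}). So the images of all polynomial modules are subquotients of multiples of a single module. In particular the images of the determinants have finite order, and the first claim follows.

Projective modules over a finite dimensional Hopf algebra are injective. A projective object of $\T^\pm$, being a subquotient of some $\Phi^\pm(X)$, is thus a summand of it. Applying this to the projective cover of a submodule gives the second claim.
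\end{proof}

\begin{lemma}\label{domain}
$B$ is a Noetherian domain.
\end{lemma}

\begin{proof}
By (\ref{hom}), the isomorphisms (\ref{period}) and their inverses are given by matrices with entries in $A^+\cap B^{(r)}$. These entries are central in $B^{(r)}$, on which $c^+$ is the flip. The classical group $G$ acts on $B^{(r)}$, and the matrices define an equivariant homomorphism from $\kk[G]$ to its center. Here $G$ acts on itself by conjugation twisted with the $(r'-r)$-th Frobenius map. By Lang's theorem this $G$-variety is $G/K$, where $K=G(\mathbb F_{p^{r'-r}})$ is finite.

An equivariant algebra over $G/K$ is induced from its fiber $\bar B$. Thus $B^{(r)}=(\kk[G]\ot\bar B)^K$. Some finite dimensional $G$-module $X$ has the regular $K$-module as a summand, and ${\rm Hom}_K(X,\bar B)={\rm Hom}_G(X,B^{(r)})$ is finite dimensional. Hence so is $\bar B$. Passing to polynomial parts gives
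\[
B^{(r)}_\pol=(\kk[{\rm Mat}]\ot\bar B)^K,\qquad {\rm Mat}=\prod_j{\rm Mat}_{n_j}.
\]
This is a finite module over the Noetherian central subring $\kk[{\rm Mat}]^K$.

Now $O_\pol$ is generated over $O^{(r)}_\pol$, on either side, by its components of bounded degree. By exactness of $\F$ the same holds for $B_\pol$. So $B_\pol$ is a connected graded Noetherian PI algebra. The Koszul complex of $O_\pol$ is a finite complex of comodules, and $\F$ turns it into a finite free resolution of $\kk$ over $B_\pol$. Hence $B_\pol$ has finite global dimension. By Stafford and Zhang \cite{SZ}, a connected graded Noetherian PI algebra of finite global dimension is a domain. Finally, $B$ is the localization of $B_\pol$ at the determinants, which are normal elements.
\end{proof}

Let $D$ be the division ring of fractions of $B$. The action of $U$ extends to $D$, as Hopf actions extend to Artinian classical quotient rings \cite{SV}.

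\begin{lemma}\label{sub}
Let $R$ be of type ${\rm GL}(n)$ and let $R^{\pm1}(W\ot V)=V\ot W$ for one sign. Then $R$ preserves $W\ot W$ and $W\ot V+V\ot W$. The induced symmetries on $W$ and $V/W$ are of types ${\rm GL}(\dim W)$ and ${\rm GL}(n-\dim W)$.
\end{lemma}

\begin{proof}
The first claim follows from $R-R^{-1}=v-v^{-1}$. Take $s=1$ and $N=N_1$, and let $t:V\ot D\to N\ot D$ be the isomorphism (\ref{gal}). The product $t_r\cdots t_1$ intertwines the Hecke actions on $V^{\ot r}\ot D$ and $N^{\ot r}\ot D$. Since $D$ is a division ring, there is a coordinate subspace $N_I$ for which the block $t':W\ot D\to N_I\ot D$ of $t$ is invertible. Coordinate projections and inclusions commute with the standard symmetry. So $t'_r\cdots t'_1$ is an isomorphism of Hecke modules, and $\Lambda^r(W)\ot D\cong\Lambda^r(N_I)\ot D$. For $V/W$ use an invertible block of $t^{-1}$.
\end{proof}

\section{Invariant subspaces}

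In this section we prove the following statement.

\begin{lemma}\label{key}
Suppose that some $n_j>1$. If $\ell=3$, suppose also that no $n_j$ equals $3$. Then some block $V_j$ has an invariant subspace different from $0$ and $V_j$.
\end{lemma}

If all $E_i$ vanish on a module, its weights satisfy $(\l,\a_i)\in\ell\ZZ$. As $\ell\ge3$, all $F_i$ then vanish too, and conversely. We distinguish whether this happens on $A^+$ and $A^-$.

\subsection{Cases with nontrivial action on a braided center}

Suppose that some $E_i$ acts nontrivially on $A=A^+$. The case of $A^-$ is the mirror image, obtained by reversing products and interchanging $E_i$ with $F_i$. We localize at highest weight vectors, much as in \cite{BS}.

Call a weight vector {\em primitive} if all $E_i$ kill it. By (\ref{braid}), a primitive $a\in A$ of weight $\l$ satisfies $ab=v^{-(\l,\mu)}ba$ for all $b\in B$ of weight $\mu$. Inverting all nonzero such $a$ gives a $U$-stable subalgebra $\hat A\subset D$, graded by weights. Its nonzero primitive elements are invertible and obey the same commutation rule. Their weights form a group $\Pi$. Since there are no zero divisors,
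\begin{equation}\label{iso}
v^{(\l,\l)}=1,\qquad q^{(\l,\mu)}=1\qquad(\l,\mu\in\Pi).
\end{equation}
In particular, an element $\g$ of the root lattice can lie in $\Pi$ only if $\ell$ divides $(\g,\g)/2$.

{\bf i) A coordinate.}
We claim that there are an index $i$ and an element $x\in\hat A$ of weight $-\a_i$ with
\begin{equation}\label{x}
E_jx=\delta_{ij}\ \hbox{ for all } j,\qquad
2\a_i+\a_j,\ \a_i+2\a_j\notin\Pi\ \hbox{ for } \a_j \hbox{ adjacent to } \a_i .
\end{equation}
Put $d_j=\e_j+\e_{j+1}+\e_{j+2}$ whenever the three indices lie in one block. Modulo 3, the vectors $\a_j-\a_{j+1}$, $2\a_j+\a_{j+1}$ and $\a_j+2\a_{j+1}$ are $\pm d_j$.

Suppose first that $\ell\ge4$, or that $\ell=3$ and no element of $\Pi$ is congruent to a $d_j$ modulo 3. Then the second condition holds for every $i$, and no difference of distinct simple roots lies in $\Pi$. The $E_j$ act locally nilpotently on $A$, so there is a weight vector $a\in A$ whose images $E_ja$ are primitive and not all zero. Only one of them, say $E_ia$, can be nonzero. Put $x=a(E_ia)^{-1}$.

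Otherwise $\ell=3$ and there is a nonzero primitive $a$ of weight $\l\equiv d_j$. The block has at least four elements, so it contains $\a_i$ for $i=j-1$ or $i=j+2$. Then $(\l,\a_i)\equiv\pm1$, and a multiple $x$ of $F_i(a)a^{-1}$ satisfies the first condition. The second follows from (\ref{iso}), because $d_{i-1}$ and $d_i$, where defined, have scalar product 1 or 2 with $d_j$. This proves the claim.

Write $x$ as a fraction with primitive denominator and apply the definition of $A$ to the numerator. This gives
$(v-v^{-1})F_ib=bx-xK_i^{-1}(b)$ for $b\in B$. Both sides are skew derivations of the same kind, so the identity holds in $D$. Hence
\begin{equation}\label{Fx}
F_ix=-vx^2 .
\end{equation}

{\bf ii) A graph.}
Let $N$ be the vector module of the block of $\a_i$. Write $N=N'\oplus N''$, where $N'$ is spanned by the $e_a$ with $a\le i$ and $N''$ by the $e_b$ with $b>i$. Let $\mathfrak l$ denote the set of generators $E_j,F_j$ with $j\ne i$.

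The vectors $F_jx$ for $\a_j$ orthogonal to $\a_i$, and $F_j^2x$ for $\a_j$ adjacent to $\a_i$, are primitive. They vanish by (\ref{iso}) and (\ref{x}). By the Serre relations and $v+v^{-1}\ne0$, the vectors $F_a\cdots F_{i-1}F_{b-1}\cdots F_{i+1}x$ therefore span a copy of the $\mathfrak l$-module $N'^*\ot N''$. This gives an $\mathfrak l$-linear map $\psi:N''\to N'\ot\hat A$ with
\[
\psi(e_{i+1})=e_i\ot x+\sum_{a<i}e_a\ot x_a,\qquad x_a\in\kk\,F_a\cdots F_{i-1}x .
\]
Put
\[
m_b=e_b\ot1-v^{-1}\psi(e_b),\qquad \G=\sum_{b>i}m_b\hat A .
\]
Then $E_im_{i+1}=0$, and so $E_im_b=0$ for all $b$. Thus both summands of
\[
N\ot\hat A=\G\oplus(N'\ot\hat A)
\]
are stable under $\mathfrak l$ and $E_i$. We shall use the following observation twice.

$(*)$ {\em Let $\sum_ae_a\ot f_a\in N'\ot\hat A$ be primitive of weight $\mu$, and let $f_a$ be its last nonzero component. Then $f_a$ is primitive, so $\mu-\e_a\in\Pi$.}

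We show that $F_im_b\in\G$, first for $b=i+1$ and then for $b=i+2$. In each case the component $y$ of $F_im_b$ in $N'\ot\hat A$ is primitive. It is also killed by $F_j$ for $j<i-1$. If $y\ne0$, its last nonzero component therefore has index $a=i$ or $a=i-1$. The case $(a,b)=(i,i+1)$ is excluded by (\ref{Fx}), since that component equals $-v^{-1}(F_ix+vx^2)$. In the other three cases $(*)$ puts $2\a_i+\a_{i\pm1}$ or $\a_{i-1}+2\a_i+\a_{i+1}$ into $\Pi$. This contradicts (\ref{x}) or (\ref{iso}). For $b>i+2$ we use $F_im_b=F_{b-1}F_im_{b-1}$. So $\G$ is stable under all $E_j$ and $F_j$.

{\bf iii) Divided powers.}
Let $u$ be $E_j^{(r)}$ or $F_j^{(r)}$, and suppose that the lower divided powers preserve $\G$. If $\ell\nmid r$, then $u$ is a multiple of a product of them. If $\ell\mid r$, let $\varphi:\G\to N'\ot\hat A$ be the corresponding component of $u$. By the coproduct formula, the kernel of $\varphi$ is a right $\hat A$-module. Moreover $u$ commutes with every $E_k$ and $F_k$ up to sign, modulo terms already known to preserve $\G$. Hence $\varphi(m_{i+1})$ is primitive. If it were nonzero, $(*)$ would give $\g=\e_{i+1}-\e_a\pm r\a_j\in\Pi$, although $(\g,\g)/2\equiv1$ modulo $\ell$. So $\varphi(m_{i+1})=0$. Applying $F_{i+1},F_{i+2},\dots$ gives $\varphi(m_b)=0$ for all $b$, and $\varphi=0$.

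Thus $\G$ is $U$-stable. Clearing denominators shows that $\G\cap(N\ot A)\ne0$. Let $X$ be a nonzero finite dimensional submodule of this intersection. By (\ref{hom}) its inclusion defines a nonzero map $\Phi^+(X)\to\Phi^+(N)$. The rank of this map is the dimension of the $D$-span of $X$, which is at most $\dim N''$. Its image is the required invariant subspace.

\subsection{Cases with trivial action on both braided centers}

Now suppose that all $E_i,F_i$ vanish on $A^+$ and $A^-$. We derive a contradiction. The argument plays the role which the fixed point theorem for automorphisms of semisimple Lie algebras has in \cite{BD}.

{\bf i) Simple modules.}
Let $\Phi$ be $\Phi^+$ or $\Phi^-$, with its category $\T$. Let $\T_0$ consist of the subquotients of the $\Phi(Z)$, $Z\in\C_0$. Denote by $Y_0$ and $Y^0$ the largest submodule and the largest quotient of $Y$ in $\C_0$. By our assumption, the invariant vectors of $\Phi(Y)$ lie in $\Phi(Y_0)$. Hence, for $Z\in\C_0$, every map $\Phi(Z)\to\Phi(Y)$ lands in $\Phi(Y_0)$, and every map $\Phi(Y)\to\Phi(Z)$ factors through $\Phi(Y^0)$.

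Let $L$ be restricted. By (C), the canonical map $L\ot(L^*\ot X)_0\to X$ is injective, and the canonical map $X\to L\ot(L^*\ot X)^0$ is surjective. Every map $\Phi(X)\to\Phi(L\ot Z)$ is this surjection followed by a map $1\ot f$. So by Lemma \ref{finite}, the submodules of $\Phi(L\ot Z)$ are the $\Phi(L)\ot Z'$ with $Z'\subset\Phi(Z)$. For trivial $L$ we also see that each object of $\T_0$ is a quotient of some $\Phi(Z)$, $Z\in\C_0$. This has two consequences.

(a) A submodule of $\Phi(Y)$ which belongs to $\T_0$ lies in $\Phi(Y_0)$.

(b) The simple objects of $\T$ are the $\Phi(L)\ot Z'$ with $L$ restricted and $Z'\in\T_0$ simple. The object determines $L$ up to determinants.

For the uniqueness in (b), let $L$ and $L'$ give the same object. Then $\Phi(L^*\ot L')$ has a nonzero submodule in $\T_0$. By (a), $(L^*\ot L')_0\ne0$, so $L'\cong L\ot Z$ with $Z\in\C_0$. Comparing highest weights gives $\dim Z=1$.

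{\bf ii) Comparison of $\Phi^+$ and $\Phi^-$.}
We claim that $\Phi^+(Y)\in\T^-$ if the weights of $Y$ lie in the root lattice. Let $H_{\rm ad}\subset H$ be the Hopf subalgebra spanned by the coefficients of the $\F(Y)$ for such $Y$.

Let $\mathcal U\subset H^*={\rm End}\,\F$ be the finite dimensional algebra of operators by which $H$ acts on the modules $\Phi^+(X)$. Since $c^+_{X,Y}=(c^-_{Y,X})^{-1}$, it is also the span of the matrix coefficients of the objects of $\T^-$. In the same way, a matrix coefficient $u$ of $\Phi^+(Y)$ is the operator by which an element of $H_{\rm ad}$ acts on the modules $\Phi^-(X)$. We must show that $u\in\mathcal U$.

The two actions of $H_{\rm ad}$ agree on $\F(X_0)$. So every invariant vector of $\Phi^+(X)$ is $H_{\rm ad}$-invariant in $\Phi^-(X)$. By duality, $u$ commutes with all $H$-maps $\Phi^+(X)\to\Phi^+(X')$. By Lemma \ref{finite} it preserves every $\mathcal U$-submodule of every $\F(X)$. Apply this to the submodule of $\F(X^{\oplus\dim X})$ generated by a tuple of basis vectors. We find that $u$ agrees on each $\F(X)$ with an element of $\mathcal U$. Since $\mathcal U$ is finite dimensional, $u\in\mathcal U$.

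{\bf iii) Adjoint modules.}
For $n_j>1$ let $\Ad_j$ be the simple module whose highest weight is the highest root $\theta$ of the $j$-th block. It is restricted and self-dual. Its dimension is $n_j^2-1$ or $n_j^2-2$, and it is 3 if $n_j=2$. It is the only nontrivial composition factor of $N_j\ot N_j^*$. The double braiding gives a map $N_j\ot N_j^*\to\Ad_j\ot\Ad_j^*$, which by (\ref{braid}) is nonzero on a root vector. So $\Ad_j$ is a composition factor of $\Ad_j\ot\Ad_j^*$.

Let $d$ be the least block size greater than 1, and let $n_j=d$. We claim that
\begin{equation}\label{ad}
\Phi^+(\Ad_j)\cong\Phi^-(\Ad_k)\quad\hbox{for some $k$ with } n_k=d .
\end{equation}
By i) and ii), the simple module $Q=\Phi^+(\Ad_j)$ has the form $\Phi^-(L)\ot Z'$, where $Z'$ is a subquotient of $\Phi^-(Z)$ for a simple $Z\in\C_0$. The weights of $Z^*\ot Z$ lie in $\ell\ZZ^n$, so $\Phi^+$ and $\Phi^-$ agree on it. Thus $Z'^*\ot Z'$ is a submodule of $Q^*\ot Q$ which belongs to $\T_0^+$. Since $(\Ad_j^*\ot\Ad_j)_0$ is a line, (a) gives $\dim Z'=1$. So $\dim L=\dim\Ad_j<d^2$, and by (b) $L$ is self-dual up to determinants.

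It follows that, up to determinants, $L$ is a module for a single block $k$, of size $m\ge d$. If $m=2$, then $\dim L=3$ and $L=\Ad_k$. Let $m\ge3$. The highest weight $\l$ is self-dual and its Weyl orbit has fewer than $m^2$ elements. This leaves $\l=a\theta$, or $\l=(a,\dots,a,0,\dots,0)$ with $m/2$ entries $a$. If $a\ge2$, choose a simple root $\a$ with $(\l,\a)=a$. Then $\l-\a$ is a weight of $L$, and the orbits of $\l$ and $\l-\a$ together have at least $m(m-1)+m$ elements, which is too many. So $a=1$. The middle exterior power has dimension 6, 20 or at least $m^2$, and none of these is $d^2-1$ or $d^2-2$. Hence $L=\Ad_k$, and comparing dimensions gives $m=d$.

Now $Q$ is a composition factor of $Q\ot Q^*\cong\Phi^-(\Ad_k\ot\Ad_k^*)$. So it is a factor of $\Phi^-(X)$ for a composition factor $X$ of $\Ad_k\ot\Ad_k^*$. By (b), the highest weight of $X$ is $\theta+\ell\nu$ up to determinants, with $\nu$ dominant. Its scalar product with $\theta$ is at most $4<2+\ell$. Hence $X=\Ad_k$, which proves (\ref{ad}).

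{\bf iv) The contradiction.}
The map $j\mapsto k$ in (\ref{ad}) has a cycle. Let $X$ be the tensor product of the $\Ad_j$ along it. Then $X$ is restricted and $\Phi^+(X)\cong\Phi^-(X)$. Put $Y=X\ot X^*$, let $e:Y\to\kk$ be an invariant nondegenerate pairing, and for $T\in\C$ put
\[
\sigma_T=(c^+_{X,T}\ot1)(1\ot c^-_{X^*,T}):\ Y\ot T\to T\ot Y .
\]
Let $Y'\subset Y$ be the common kernel of the maps $Y\to T\ot T^*$ adjoint to $(1\ot e)\sigma_T-e\ot1$. The isomorphism gives a nonzero invariant vector of $\Phi^+(X)\ot\Phi^-(X^*)$. This vector lies in $\F(Y')$, so $Y'\neq0$.

We now compute in the standard quantum group. The matrix entries of the $\sigma_T$ make $Y$ a right $O$-module, and
\[
Y'=\{y:\ e(yh)=\epsilon(h)e(y)\hbox{ for all }h\in O\}
\]
is a submodule. Let $T$ be the exterior power whose highest weight vector $t$ has $F_it\ne0$. By (\ref{braid}), the entries of $\sigma_T$ from $t$ to $F_it$ and from $F_it$ to $t$ are $E_i\ot1$ and $1\ot F_i$, multiplied by invertible diagonal operators. Together these operators act nilpotently, so they have a common null vector in $Y'$. By (C) it is the product of a highest weight vector of $X$ and a lowest weight vector of $X^*$. Such a product generates $Y$ under $U$, so $Y'=Y$. But then $e\circ(E_i\ot1)=0$ for all $i$, and all $E_i$ vanish on $X$. This is false, and Lemma \ref{key} is proved. \hfill$\square$

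\section{Solutions for GL(n)}

Let $\kk$ again be any algebraically closed field. A {\em Belavin--Drinfeld triple} is a bijection $\tau:\Gamma_1\to\Gamma_2$ between sets of simple roots of GL($n$) which preserves scalar products and has no cycles. An alternating bicharacter $\w:\ZZ^n\times\ZZ^n\to\kk^\times$ is {\em compatible} with $\tau$ if
\begin{equation}\label{link}
\w(\a-\b,\l)=v^{(\a+\b,\l)}\qquad\hbox{for all }\l\in\ZZ^n
\end{equation}
whenever $\b=\tau\a$. The appendix attaches a Hecke symmetry $R(\tau,\w)$ to each compatible pair.

\begin{theorem}\label{main}
Let $q^2\ne1$ and $q^3\ne1$. Every $R(\tau,\w)$ is of type ${\rm GL}(n)$, and every Hecke symmetry of type ${\rm GL}(n)$ is isomorphic to $R(\tau,\w)$ for exactly one compatible pair $(\tau,\w)$.
\end{theorem}

\begin{theorem}\label{three}
Let $q^2\ne1$, and let $R$ be of type ${\rm GL}(n)$ with $n>1$. Unless $n=3$ and $q^3=1$, there is a subspace $0\neq W\ne V$ with $R(W\ot V)=V\ot W$ or $R(V\ot W)=W\ot V$. The symmetries induced on $W$ and $V/W$ are again of type ${\rm GL}$.
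\end{theorem}

\begin{center}
\begin{tabular}{|c|l|}\hline
order of $q$ & Hecke symmetries of type GL($n$)\\ \hline
$\ge4$ or $\infty$ & one family for each triple, with $\binom{n-|\Gamma_1|}{2}$ parameters\\ \hline
$3$ & iterated extensions of solutions of dimensions 1 and 3\\ \hline
\end{tabular}\\[3mm]
{\bf Table 1: GL(n) quantum matrix groups}
\end{center}

For $n=3$ there are three triples, with 3, 1 and 1 parameters. This agrees with the solutions (B1) and (B2) of \cite{EO}, taken with their twists and with the exchange of plane and coplane.

Over $\overline{\mathbb F}_p$, Theorem \ref{three} consists of Lemmas \ref{key} and \ref{sub} for $s=1$. For fixed $n$ its counterexamples form a constructible subset of a scheme of finite type over $\ZZ$. If such a set is nonempty, it has a point over a finite field. So the theorem holds over every $\kk$. We now prove Theorem \ref{main}.

\subsection{Degeneration to a standard R-matrix}

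Put $p_{ab}=\w(\e_a,\e_b)v^{\delta_{ab}}$. Write $[a<b]$ for 1 or 0 according as $a<b$ or not. The multiparameter standard R-matrix is
\[
R_\w(e_a\ot e_b)=p_{ab}\,e_b\ot e_a+(v-v^{-1})[a<b]\,e_a\ot e_b .
\]
Give the matrix unit $e_{ab}\ot e_{cd}$ the weight $\e_a-\e_b+\e_c-\e_d$. We claim that for $R$ as in Theorem \ref{main} there are a basis, a bicharacter $\w$ and a linear form $h:\ZZ^n\to\ZZ$ with
\begin{equation}\label{deg}
R=R_\w+(\hbox{terms of weights $\g$ with } h(\g)>0).
\end{equation}
Only finitely many sign patterns of $h$ matter, so we may again assume $\kk=\overline{\mathbb F}_p$.

Start with the trivial block form. Given a block form with some $n_j>1$, take $W\subset V_j$ from Lemma \ref{key} and choose a complement $W'$ in $V_j$. By (\ref{inv}) and Lemma \ref{sub}, $R$ never decreases the number of tensor factors from $W$. The part $R'$ of $R$ which preserves this number is again a Hecke symmetry. It maps $W\ot W'$ to $W'\ot W$ or conversely, according to the sign in (\ref{inv}). By Lemma \ref{sub}, $R'$ is in block form, with $V_j$ replaced by $W$ and $W'$ in the appropriate order.

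We repeat this with $R'$. After $n-1$ steps all blocks are lines, and the symmetry is some $R_\w$. For $h$ we take a combination of the $n-1$ counting functions with rapidly decreasing positive coefficients. This proves (\ref{deg}).

\subsection{First order deformations}

Call a pair $(\a,\b)$ of simple roots a {\em link} of $\w$ if it satisfies (\ref{link}). For two links, antisymmetry of $\w$ gives $q^{(\a,\a')}=q^{(\b,\b')}$. Since $q^2$, $q^{-1}$ and 1 are distinct, the links form the graph of an isometric bijection $\tau_\w$. A cycle with sum $\g$ would give $q^{(\g,\l)}=1$ for all $\l$, although $\g$ has a coordinate equal to 1. So $\tau_\w$ is a triple, and the triples compatible with $\w$ are its restrictions. The weights $\b-\a$ of the links are linearly independent.

A first order deformation of $R_\w$ is a solution of the linearized braid and Hecke relations. It is trivial if it has the form $[g\ot1+1\ot g,R_\w]$. Over $\mathbb C$ such deformations were computed in \cite{FG}. We need the following bound over any field.

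\begin{lemma}\label{tangent}
The space of first order deformations of weight $\g\ne0$, modulo trivial ones, has dimension at most one if $\g$ is the weight of a link. Otherwise it vanishes.
\end{lemma}

\begin{proof}
The matrix algebra $M$ of $R_\w$ has the relations
\begin{equation}\label{frt}
p_{ji}\,t_{jk}t_{il}-p_{kl}\,t_{il}t_{jk}=(v-v^{-1})([k<l]-[i<j])\,t_{ik}t_{jl}.
\end{equation}
It has a basis of ordered monomials and so is Koszul. Its dual $M^!$ is the tensor algebra of ${\rm End}\,V$ modulo the commutant of $R_\w$. The space $\Ext_M(\kk,\kk)$, taken at the counit, is the cohomology of $M^!$ for the graded commutator with $I={\rm id}_V$.

By the Hecke relation a deformation has the form $[J,R_\w]$, with a unique $J\in M^!_2$. The algebra $\mathcal H_3$ is semisimple, so the deformed action on $V^{\ot3}$ is conjugate to the original one. Thus there is one operator which differs from $J\ot I$ by an element commuting with $(R_\w)_{12}$, and from $I\ot J$ by an element commuting with $(R_\w)_{23}$. This says that $J$ is a cocycle. Coboundaries give trivial deformations. It therefore suffices to bound $\Ext^2_M(\kk,\kk)$ in weight $\g$.

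Give $t_{ab}$ the height $|a-b|$. For $i\ne j$ and $k\ne l$, a nonzero right side of (\ref{frt}) has larger height than the left side, unless all four generators lie weakly on one side of the diagonal. In that case the heights agree. Rescaling the generators according to height degenerates $M$ to the algebra $M'$ in which the terms of larger height are dropped. The ordered monomials remain a basis. By semicontinuity it suffices to treat $M'$.

In $M'$ the $t_{cc}$ commute with each other, and (\ref{frt}) gives
\[
t_{cc}t_{ab}=\w(\delta,\e_c)\,v^{(|\delta|,\e_c)}\,t_{ab}t_{cc},\qquad \delta=\e_a-\e_b\neq0,
\]
where $|\delta|$ is the positive root among $\pm\delta$. Inverting the $t_{cc}$ does not change Ext. It gives a skew group ring $\mathcal N\rtimes\ZZ^n$, where $\mathcal N$ is generated by the $t_{aa}^{-1}t_{ab}$ with $a\ne b$. The algebra $\mathcal N$ is connected and graded by pairs $(\b,\a)$, which record the sums of $|\delta|$ over the upper and over the lower generators. In degree $(\b,\a)$ the weight is $\b-\a$, and $\ZZ^n$ acts by the character $\w(\b-\a,\cdot)\,v^{(\a+\b,\cdot)}$. Only trivial characters contribute to the spectral sequence $H^a(\ZZ^n,\Ext^b_{\mathcal N}(\kk,\kk))$.

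The term $b=0$ has weight zero. By (\ref{frt}) with $j<i=k<l$ and its transpose, $\mathcal N$ is generated in the degrees of the simple roots. Its minimal relations have degrees $(\b,\a)$ with $\a,\b$ simple, or $(\eta,0)$ or $(0,\eta)$ with $\eta$ a sum of two distinct positive roots. In degree $(\eta,0)$ or $(0,\eta)$ the character takes the value $q^{(\eta,\eta)/2}$ at $\eta$. For these relations, and for the generators, this value is $q$, $q^2$ or $q^3$, so they do not contribute. What remains is one commutation relation for each pair of simple roots. Its character is trivial exactly when the pair is a link.
\end{proof}

\subsection{Deformations of all orders}

The component of weight zero of $R(\tau_\w,\w)$ is $R_\w$. Its other weights have the form $\sum m_\a(\tau_\w\a-\a)$ with integers $m_\a\ge0$. Multiply each such component by $\prod c_\a^{m_\a}$ and call the result $R_\w(c)$. If all $c_\a\ne0$, this is a diagonal conjugation. Hence $R_\w(c)$ is a Hecke symmetry for all $c$. Its derivative in $c_\a$ at $c=0$ is nonzero and has weight $\tau_\w\a-\a$. It is not a trivial deformation, because this weight is not a root. By Lemma \ref{tangent}, these derivatives and the trivial deformations span all first order deformations of nonzero weight.

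Let $R$ have the form (\ref{deg}). Suppose that it agrees with $R_\w(c)$ in all $h$-degrees below $m$, where $c$ is supported on links of positive degree below $m$. For $m=1$ this holds with $c=0$. The difference in degree $m$ is a first order deformation of $R_\w$. We remove it by choosing the $c_\a$ of degree $m$ and changing the basis by $1+g$, with $g$ of degree $m$. Only finitely many degrees occur, so finally $R\cong R_\w(c)$. A diagonal change of basis makes every nonzero $c_\a$ equal to 1. Thus $R$ is isomorphic to the matrix $R_{\w,\Gamma}$ for which $c$ is the indicator function of a set $\Gamma$ of links.

\subsection{Automorphisms and equivalences}

The matrices $R_{\w,\Gamma}$ and $R(\tau,\w)$ all admit the automorphisms ${\rm diag}(z,z^2,\dots,z^n)$. A maximal torus of automorphisms containing these is diagonal, and its weight spaces are the coordinate lines. Maximal tori are conjugate, so an isomorphism between two such matrices can be chosen monomial. It then preserves the components of weight zero, and the entries $(v-v^{-1})[a<b]$ force it to be diagonal. Hence $\w$ is an invariant, and so is the set of links whose weights occur in the matrix. In particular the $R_{\w,\Gamma}$ are pairwise nonisomorphic.

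Each $R(\tau,\w)$ has the form (\ref{deg}), for any $h$ which is positive on the weights of the links. It is therefore isomorphic to some $R_{\w,\Gamma}$, and the invariants show that $\Gamma$ is the graph of $\tau$.

It remains to check that $R(\tau,\w)$ is of type GL($n$). It degenerates to $R_\w$. By semicontinuity, $\dim\Lambda^r\le\binom nr$ and the antisymmetrizer of $\mathcal H_r$ has rank at least $\binom nr$. The antisymmetrizer factors through $\Lambda^r$, so equality holds. Theorem \ref{main} is proved. \hfill$\square$

\section{Poincar\'e series and ordered monomials}

Let $q^2\ne1$ and let $R$ be of type GL($n$). Over $\overline{\mathbb F}_p$ the functor of Lemma \ref{functor} is exact and preserves dimensions. It carries the presentation of each component of the standard even plane to that of $S$. Applied on both sides, it does the same for the matrix algebra. So these algebras have the series $(1-t)^{-n}$ and $(1-t)^{-n^2}$. As in section 4, this passes degree by degree to every field. The result includes $q^3=1$. It covers the cases C and C$'$, whose full Poincar\'e series was left open in \cite{EO}: their odd planes are Koszul dual to regular algebras of dimension three \cite{AS}.

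If also $q^3\ne1$, use the basis of (\ref{deg}) and give $t_{ab}$ the degree $h(\e_a-\e_b)$. The relations $RT_1T_2=T_1T_2R$ are then the relations (\ref{frt}) plus terms of lower degree. Hence the ordered monomials span the matrix algebra, and by the Poincar\'e series they form a basis. The same holds for the planes. So every solution with $q^2,q^3\ne1$ has a normal ordering.

The exception in Theorem \ref{three} does occur. The plane and the coplane of solution (C1) of \cite{EO} have the Fermat cubic as their point scheme in the sense of \cite{ATV}. An invariant subspace would give one of them a two-dimensional quantum plane as a quotient, and so would put a line into this cubic. On the other hand, $R(\tau,\w)$ has the invariant subspace spanned by $e_{i+1},\dots,e_n$ for any $\a_i\notin\Gamma_2$. Hence the condition $q^3\neq1$ cannot be removed from Theorem \ref{main}.

\appendix
\section{Appendix: R-matrices}

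We recall the matrices of \cite{GGS} in the form given in \cite{Sch}. Put $e_\a=e_{ab}$ for $\a=\e_a-\e_b$. Extend $\tau$ additively to the positive roots in the span of $\Gamma_1$, and write $\a\prec\b$ if $\b=\tau^m\a$ with $m\ge1$. Let ${\rm sgn}(\a,\b)$ be $(-1)^{{\rm ht}\,\a-1}$ if $\tau^m$ reverses the order of the simple roots in $\a$, and 1 otherwise. Put
\[
a=\sum_{\a\prec\b}{\rm sgn}(\a,\b)\,(e_{-\a}\ot e_\b-e_\b\ot e_{-\a}),\qquad
r=\frac12\sum_ie_{ii}\ot e_{ii}+\sum_{\a>0}e_{-\a}\ot e_\a ,
\]
as matrices over $\mathbb Q$. Fix rational powers of $v$ in $\kk$. Form $\tilde a$ by replacing each entry $x$ of $a$ with $xv^{xy}$, where $y$ is the corresponding entry of $ar+ra+a^2$.

By \cite{BD} there is a rational alternating form $s$ with $2s(\a-\tau\a,\cdot)=(\a+\tau\a,\cdot)$ for $\a\in\Gamma_1$. The quotient of $\ZZ^n$ by the vectors $\a-\tau\a$ is free of rank $n-|\Gamma_1|$. The compatible $\w$ are therefore the bicharacters $\sigma^2$, where $\sigma=v^s\sigma'$ and $\sigma'$ is an alternating bicharacter of this quotient. Let $\sigma$ act on $e_i\ot e_j$ by $\sigma(\e_i,\e_j)$, let $P$ be the flip, and let $R_1$ be $R_\w$ for $\w=1$. Then
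\[
R(\tau,\w)=\sigma^{-1}\big(R_1+(v-v^{-1})P\tilde a\big)\,\sigma .
\]
For $\sigma'=1$, the main theorem of \cite{Sch} states that this is a Hecke symmetry. That theorem is an identity of Laurent polynomials with integer coefficients in a root of $v$, so it holds over $\kk$. The factor $\sigma'$ is a twist by diagonal automorphisms and preserves both relations. By section 4.4, for $q^2,q^3\ne1$ the isomorphism class depends only on $\tau$ and $\w$.

\end{document}
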